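# A sharp finiteness theorem for factor analysis via confounding bridges

Claude

*Autonomous unpublished manuscript*

**Abstract.** A covariance matrix fits the one-factor model exactly when every four of its variables do, and it fits the two-factor model exactly when every six do. Whether subsets of bounded size decide the model with $m\ge3$ factors has been an open question. In this paper we show that they do, and that the smallest sufficient size is $\lfloor (m+3)^2/4\rfloor$. The natural guess $2m+2$ therefore fails for every $m\geq 3$. We also prove that $2m+2$ is the exact size needed for the polynomial equations of the model, where only the existence of a bound was known. Both proofs use confounding bridges, which are combinations of observed variables that reproduce the latent part of another variable. The first result extends to vector-valued variables and to nonlinear transformations. It also yields a test, computed from small subsets, that remains consistent when the number of variables far exceeds the sample size.

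## 1 Introduction

Factor analysis explains the correlations among $p$ observed variables by $m$ latent ones. Its covariance matrices form the set
$$
F_{p,m}=\{\Psi+\Lambda\Lambda^{\mathrm T}:\ \Psi\text{ diagonal and positive definite},\ \Lambda\in\mathbb R^{p\times m}\}.
$$
Since Spearman (1904), the model has been checked on a few variables at a time. Tetrads involve four variables and are used with one factor, while the pentads of Kelley (1935) involve five and are used with two. Such constraints underlie confirmatory tetrad analysis (Bollen and Ting, 2000) and algorithms for discovering latent causes (Silva et al., 2006). It is therefore important to know whether a matrix can pass every check on small subsets and still lie outside the model.

Finiteness questions of this kind were raised by Drton, Sturmfels and Sullivant (2007). For the model itself, Drton and Xiao (2010) proved that subsets of four variables suffice when $m=1$, and subsets of six when $m=2$; see also Bekker and de Leeuw (1987) for one factor. A second line of work concerns the polynomial equations of the model and disregards its inequalities. Brouwer and Draisma (2011) showed by computer that the ideal of the two-factor model is generated by equations in at most six variables. For every $m$, Draisma (2010) proved by a Noetherianity argument that equations in boundedly many variables define the Zariski closure of the model, without giving the bound. To our knowledge, finiteness of the model itself has not been established for any $m\ge3$, and the subset size for the equations has not been determined.

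In this paper we answer both questions for every $m$. The smallest subset size that decides the model is
$$
p^*_m=\left\lfloor (m+3)^2/4\right\rfloor ,
$$
and the smallest that decides its equations is $2m+2$. Table 1 compares the two.

**Table 1.** Smallest sufficient subset sizes.

| Number of factors $m$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| Equations, $2m+2$ | 4 | 6 | 8 | 10 | 12 | 14 |
| Model, $p^*_m$ | 4 | 6 | 9 | 12 | 16 | 20 |

Our starting point is the generalized tetrad constraint of Ying, Zhang, Luo and Miao (2025), which builds on the confounding bridge of Miao, Geng and Tchetgen Tchetgen (2018). They find a transformation $h(W)$ on which the latent variable has the same effect as on $Y$. The residual $Y-h(W)$ must then be unrelated to a further variable that played no part in finding $h$. They use this fact to test a model for four variables. We use it to construct models: a variable that has a valid bridge can be added to a fitted factor model without adding a factor. Linear bridges also appear in classical work on identification (Anderson and Rubin, 1956) and on instrumental variables in factor analysis (Madansky, 1964). Those arguments assume rank conditions on the loadings, and we assume none.

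Section 2 shows by example why the known cases are misleading. Section 3 introduces bridges between local solutions and states the finiteness theorems. Section 4 gives a dimension-free approximate version and a test. Section 5 lists remaining questions. All proofs are in the Supplementary Material.

We write $N=\{1,\dots,p\}$ and take $m\ge1$. The entries of $\Sigma$ are $\sigma_{xy}$, and $\Sigma_S$ is its principal submatrix on $S\subseteq N$. The all-ones matrix is $J$, and $\|\cdot\|_{\max}$ is the largest absolute entry. The set of complex symmetric matrices satisfying every polynomial equation that holds on $F_{p,m}$ is denoted by $Z_{p,m}$.

## 2 Challenge for small subsets with three or more factors

Suppose $X=\Lambda U+\varepsilon$, where $U$ has identity covariance and the errors are uncorrelated with $U$ and with each other. The matrix $M=\Lambda\Lambda^{\mathrm T}$ is positive semidefinite, has rank at most $m$, and equals $\Sigma=\operatorname{cov}(X)$ off the diagonal. Its diagonal entries, the communalities, satisfy $M_{xx}<\sigma_{xx}$. Conversely, $\Sigma\in F_{p,m}$ whenever a matrix with these properties exists.

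Every off-diagonal minor of order $m+1$ vanishes on the model. Such a minor involves $2m+2$ variables, which gives the familiar lower bound.

**Example 1.** Take $m+1$ pairs of variables with unit variances, covariance $1/2$ within each pair, and covariance zero otherwise. One off-diagonal minor of order $m+1$ equals $2^{-m-1}$, so $\Sigma\notin Z_{2m+2,m}$. After any variable is deleted, one factor for each of the $m$ remaining pairs gives an exact fit.

The theorems of Drton and Xiao match this bound for $m=1,2$. The next example shows that the pattern stops there.

**Example 2.** Take three groups of three variables. Let the variances be $14$, the covariances within a group be $3$, and the covariances between groups be $-2$. This matrix is positive definite.

Delete one variable, say from the first group. Choose $b,c\in\mathbb R^3$ with $\|b\|^2=\|c\|^2=3$ and $b^{\mathrm T}c=-2$, and a unit vector $e$ orthogonal to both. Assign loadings $b$ to the second group, $c$ to the third, and $-2(b+c)\pm\sqrt5\,e$ to the two remaining variables. These loadings reproduce every covariance, with communalities $3$ and $13$. Thus any eight of the variables fit three factors.

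The nine variables together need at least four factors, as shown in Section S1.3. No equation detects this, because replacing the diagonal by $3$ gives an indefinite matrix of rank three.

The example also displays the obstacle to a general proof. Communalities need not be identified, so solutions on overlapping subsets may disagree and cannot simply be joined.

## 3 Introducing the finiteness theorems

We first show that a bridge shared by two local solutions is valid for all variables. We then use this fact to determine the subset size for the model. Finally, we treat the equations.

### 3.1 Bridges between local solutions

It costs nothing to let each variable carry a space of transformations. For each $x\in N$, let $V_x$ be a real vector space, and let $\mathcal D_x$ be any set of symmetric bilinear forms on $V_x$. For $x\neq y$, let $\Sigma_{xy}$ be a bilinear form on $V_x\times V_y$, with transpose $\Sigma_{yx}$. Write $V_S=\bigoplus_{x\in S}V_x$.

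A *solution on $S$* is a positive semidefinite form $M$ on $V_S$, of rank at most $m$, whose blocks satisfy
$$
M_{xy}=\Sigma_{xy}\quad(x\ne y),\qquad M_{xx}\in\mathcal D_x .
$$
The ordinary factor model has $V_x=\mathbb R$ and $\mathcal D_x=(-\infty,\sigma_{xx})$. Closing these intervals allows zero error variances, and taking $V_x=\mathbb R^{n_x}$ allows batteries of variables with correlated errors inside each battery.

In the factor model, $M(v,v)$ is the variance of the latent part of $v^{\mathrm T}X$. Hence $M(v-h,v-h)=0$ says that $h^{\mathrm T}X$ and $v^{\mathrm T}X$ have the same latent part. In this case we call $h$ a *bridge* for $v$, and $v-h$ its *residual*.

**Proposition 1.** *Let $M$ and $M'$ be solutions on $N\setminus\{i\}$ and $N\setminus\{l\}$, where $i\ne l$. Suppose their diagonal blocks agree on $C\subseteq N\setminus\{i,l\}$. Let $\widetilde M$ be any symmetric form on $V_N$ that has off-diagonal blocks $\Sigma_{xy}$ and agrees with $M$ on $V_C$. If $w\in V_C$ and $M(w,w)=0$, then*
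$$
\widetilde M(w,v)=0\quad\text{for all }v\in V_N. \tag{1}
$$

Equation (1) is the covariance form of the generalized tetrad constraint. A residual found inside $C$ is uncorrelated with every variable outside $C$, whatever communalities are assigned to those variables. We may therefore carry bridges from one solution into another.

### 3.2 The subset size for the model

**Theorem 1.**

*(a) For any spaces $V_x$, forms $\Sigma_{xy}$ and sets $\mathcal D_x$, there is a solution on $N$ if and only if there is one on every subset with at most $p^*_m$ elements. In particular, for $p\ge p_m^*$,*
$$
\Sigma\in F_{p,m}\iff \Sigma_S\in F_{p^*_m,m}\ \text{ for all }S\subseteq N\text{ with }|S|=p^*_m .
$$

*(b) There is a positive definite matrix of order $p^*_m$ that does not fit $m$ factors, although all its proper principal submatrices do.*

Theorem 1 settles finiteness for every $m$ and recovers both results of Drton and Xiao. The proof of (a) considers a smallest set with no solution, so that a solution exists after any one deletion. We intersect the sets on which these solutions agree, one at a time. Each intersection must lower the latent rank, for otherwise a bridge would restore the deleted variable. Each unit of rank lost accounts for a limited number of variables, and multiplying the two counts gives $p_m^*$.

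**Example 3 (nonlinear transformations).** Let $V_x$ consist of all square-integrable functions of $X_x$, and let $\Sigma_{xy}(g,h)=\operatorname{cov}\{g(X_x),h(X_y)\}$. Let $\mathcal D_x$ consist of the forms bounded above by the variance. If the variables are independent given a latent $U$ with $m+1$ values, then the covariance of conditional means given $U$ is a solution. The existence of a solution is thus a nonparametric constraint on the pairwise distributions. Theorem 1(a) shows that $p^*_m$ variables decide it. Section S1.3 shows that fewer do not, even for binary variables.

### 3.3 The subset size for the equations

The set $Z_{p,m}$ contains limits in which some communalities diverge. The following elementary description accounts for them.

**Proposition 2.** *A complex symmetric matrix $\Sigma$ lies in $Z_{p,m}$ if and only if, for some $I\subseteq N$, the diagonal of $\Sigma_{N\setminus I}$ can be changed so that its rank is at most $m-|I|$.*

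**Theorem 2.** *For $p\ge 2m+2$ and every complex symmetric $\Sigma$,*
$$
\Sigma\in Z_{p,m}\iff \Sigma_S\in Z_{2m+2,m}\ \text{ for all }S\subseteq N\text{ with }|S|=2m+2 .
$$
*The size $2m+2$ cannot be reduced.*

Theorem 2 is a sharp and explicit form of the theorem of Draisma (2010) over $\mathbb C$. Together with Theorem 1, it shows that the quadratic growth of $p^*_m$ comes from the inequalities of the model.

The proof again carries bridge residuals from one solution to another. It treats an infinite communality as one more line in a plane, a device familiar from the isotropic systems of Bouchet (1987). Its exchange step resembles the argument that a graph critical for vertex covers has at most twice as many vertices as a smallest cover (Erdős and Gallai, 1961).

## 4 A test based on small subsets

With data, constraints hold only approximately. Define
$$
\Delta(\Sigma)=\inf_{\Sigma'\in F_{p,m}}\|\Sigma-\Sigma'\|_{\max},
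\qquad
\Delta_{\rm loc}(\Sigma)=\max_{|S|\le p^*_m}\Delta(\Sigma_S).
$$
Clearly $\Delta_{\rm loc}\le\Delta$. The next result gives a converse that does not deteriorate with $p$.

**Theorem 3.** *For every $m$ and $\epsilon>0$ there is $\eta>0$ such that, for every $p$ and every real symmetric $\Sigma$ with $\|\Sigma\|_{\max}\le1$, the inequality $\Delta_{\rm loc}(\Sigma)\le\eta$ implies $\Delta(\Sigma)\le\epsilon$.*

Let $\widehat\Sigma$ be a symmetric estimator, and choose $t_n$ so that $\operatorname{pr}(\|\widehat\Sigma-\Sigma\|_{\max}>t_n)\le\alpha$. We reject $\mathbb H_0:\Sigma\in F_{p,m}$ when $\Delta_{\rm loc}(\widehat\Sigma)>t_n$.

**Proposition 3.**

*(a) The type I error is at most $\alpha$.*

*(b) Fix $m$ and $\epsilon>0$, and let $p$ and $\Sigma$ depend on $n$. Suppose $\|\Sigma\|_{\max}\le1$, $\Delta(\Sigma)>\epsilon$, $t_n\to0$, and $\|\widehat\Sigma-\Sigma\|_{\max}\to0$ in probability. Then the power tends to one.*

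For Gaussian data with variances at most one, the sample covariance meets these requirements when $\log p=o(n)$. One may take $t_n$ to be a constant multiple of $\{\log(p/\alpha)/n\}^{1/2}$. The statistic requires at most $p^{p^*_m}$ optimization problems, each of a size depending only on $m$. With smaller subsets, its population value would be zero at the alternative in Theorem 1(b).

## 5 Discussion

We have determined how many variables are needed to witness the failure of an $m$-factor model, and how many are needed to witness the failure of one of its equations. The two numbers coincide only for one and two factors. With three or more, a procedure that checks tetrad-type equations and all inequalities on the same subsets can accept a false model, even with unlimited data.

Two questions remain. First, Theorem 2 concerns the zero set of the equations. It does not show that equations in boundedly many variables generate the ideal of the model, which is the ideal-theoretic form of the question of Drton et al. (2007). Second, our proof of Theorem 3 gives no explicit dependence of $\eta$ on $\epsilon$. Such a bound would yield separation rates for the test.

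---

# Supplementary Material

## S1 Proofs of the theorems, propositions and lemmas

If $Q$ is positive semidefinite, the Cauchy–Schwarz inequality shows that $Q(w,w)=0$ implies $Q(w,\cdot)=0$. These vectors form the null space of $Q$, and the rank of $Q$ is its codimension. We write $Q|_W$ for the restriction of $Q$ to a subspace $W$.

### S1.1 Proof of Proposition 1

The forms $M$ and $M'$ agree on $V_C$, so $w$ lies in the null space of both. Let $v\in V_x$. The value $\widetilde M(w,v)$ involves only off-diagonal blocks and diagonal blocks indexed by $C$. It therefore equals $M(w,v)=0$ if $x\ne i$, and $M'(w,v)=0$ if $x=i$. Linearity gives (1). ∎

### S1.2 Proof of Theorem 1(a)

We begin with a rank identity.

**Lemma S.1.** *Let $Q$ and $Q'$ be positive semidefinite forms of finite rank on $W=W_0\oplus W_1$. Suppose $Q'-Q$ vanishes on $W_0\times W$ and is positive definite on $W_1$. Then*
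$$
\operatorname{rank}Q'=\operatorname{rank}(Q|_{W_0})+\dim W_1 .
$$

*Proof.* The form $Q'-Q$ is positive semidefinite with null space $W_0$. Hence the null space of $Q'=Q+(Q'-Q)$ is $\{w\in W_0:Q(w,w)=0\}$. Its codimension in $W$ is as stated. ∎

Solutions restrict to subsets. It therefore suffices to show that an inclusion-minimal set with no solution has at most $p^*_m$ elements. Rename this set $N$, and assume $p\ge2$. For each $j\in N$, fix a solution $M^j$ on $N\setminus\{j\}$.

Fix $i\in N$ and put $M=M^i$. For $S\subseteq N\setminus\{i\}$, let $r(S)=\operatorname{rank}(M|_{V_S})$. For $j\ne i$, define the agreement set
$$
A_j=\{x\in N\setminus\{i,j\}: M^j_{xx}=M_{xx}\}.
$$
The forms $M$ and $M^j$ coincide on $V_{A_j}$.

Fix $j\neq i$ for the moment, and let $E\subseteq N\setminus(A_j\cup\{i,j\})$. For $x\in E$, the form $\delta_x=M^j_{xx}-M_{xx}$ is nonzero and has finite rank. Choose a $\delta_x$-orthogonal decomposition
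$$
V_x=V_x^+\oplus V_x^0\oplus V_x^-,
$$
on whose summands $\delta_x$ is positive definite, zero and negative definite, respectively. Put $V_E^\pm=\bigoplus_{x\in E}V_x^\pm$ and $n_\pm=\dim V_E^\pm$. Since each $\delta_x$ is nonzero,
$$
|E|\le n_++n_- . \tag{S.1}
$$
For every $A\subseteq A_j$, Lemma S.1 gives
$$
\operatorname{rank}\bigl(M^j|_{V_A\oplus V_E^+}\bigr)=r(A)+n_+,
\qquad
\operatorname{rank}\bigl(M|_{V_A\oplus V_E^-}\bigr)=r(A)+n_- . \tag{S.2}
$$
Taking $A=A_j$, we obtain
$$
n_+\le m-r(A_j),\qquad n_-\le m-r(A_j). \tag{S.3}
$$

Now choose $l\neq i$ to minimize $r(A_l)$, and write $c=r(A_l)\le m$. Apply (S.1) and (S.3) with $j=l$ and $E=N\setminus(A_l\cup\{i,l\})$. This gives
$$
|N\setminus A_l|\le 2+2(m-c)=2(m+1-c). \tag{S.4}
$$
It remains to bound $|A_l|$.

**Lemma S.2.** *Let $j\in C\subseteq A_l$. Put $C'=C\cap A_j$ and $k=r(C)-r(C')$. Then*
$$
|C\setminus C'|\le k\max(2,\ m+1-c).
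$$

*Proof.* Take $E=C\setminus(A_j\cup\{j\})$, so that $|C\setminus C'|=|E|+1$. By (S.3) and the choice of $l$, we have $n_+\le m-c$. Let
$$
W=V_{C'}\oplus V_E^-\subseteq V_C .
$$
By (S.2), $\operatorname{rank}(M|_W)=r(C')+n_-$. This is at most $r(C)$, so $n_-\le k$.

*Case 1: $n_-\le k-1$.* Then $k\ge1$, and (S.1) gives
$$
|E|+1\le (m-c)+k\le k(m+1-c).
$$

*Case 2: $n_-=k$.* Now $M$ has the same rank on $W$ as on $V_C$. Hence every $v\in V_C$ has a bridge $h\in W$, that is, $M(v-h,v-h)=0$.

Define a form $\widetilde M$ on $V_N$ as follows. Its off-diagonal blocks are $\Sigma_{xy}$. Its diagonal blocks are $M_{xx}$ for $x\in C$ and $M^j_{xx}$ for $x\notin C$. All of these belong to the sets $\mathcal D_x$.

Because $C\subseteq A_l$, Proposition 1 applies to $M$ and $M^l$. It shows that $\widetilde M(v-h,\cdot)=0$ for each of the residuals above. Put
$$
W_0=V_{N\setminus C}\oplus W\subseteq V_{N\setminus\{j\}} .
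$$
Every vector of $V_N$ is thus the sum of a vector of $W_0$ and a vector annihilated by $\widetilde M$. It follows that $\widetilde M$ has the same rank as $\widetilde M|_{W_0}$, and is positive semidefinite if $\widetilde M|_{W_0}$ is.

On $V_{N\setminus\{j\}}$ we have
$$
M^j-\widetilde M=\bigoplus_{x\in E}\delta_x=\delta^+-\delta^- .
$$
Here $\delta^\pm$ is positive definite on $V_E^\pm$ and vanishes on the other summands of the chosen decomposition. Consider
$$
Q=M^j+\delta^-=\widetilde M+\delta^+\quad\text{on }V_{N\setminus\{j\}} .
$$
The first expression shows that $Q$ is positive semidefinite with rank at most $m+k$. The second shows that $Q$ and $\widetilde M$ agree on $W_0$. Therefore $\widetilde M$ is positive semidefinite.

Lemma S.1, applied to $\widetilde M$ and $Q$ on $W_0\oplus V_E^+$, now gives
$$
\operatorname{rank}\widetilde M+n_+\le m+k .
$$
There is no solution on $N$, so $\operatorname{rank}\widetilde M\ge m+1$. Hence $n_+\le k-1$, and (S.1) yields $|E|+1\le 2k$. ∎

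Start with $C=A_l$. While $C$ is nonempty, choose $j\in C$ and replace $C$ by $C\cap A_j$. Each step removes $j$, so the process ends at the empty set. The rank decrements $k$ sum to $r(A_l)=c$. Summing Lemma S.2 over the steps and adding (S.4), we obtain
$$
p\le 2(m+1-c)+c\max(2,\ m+1-c).
$$

If $c\le m-1$, the right side is $(c+2)(m+1-c)$. This is a product of two integers with sum $m+3$, so it is at most $p^*_m$.

If $c=m$, the right side is $2m+2$. This is also at most $p^*_m$, because $(m+3)^2-4(2m+2)=(m-1)^2\ge0$. ∎

### S1.3 Proof of Theorem 1(b)

Let $g=\lfloor (m+3)/2\rfloor$ and $s=\lceil (m+3)/2\rceil$. Then $g,s\ge2$, $g+s=m+3$ and $gs=p^*_m$. Let $G$ be the $g\times g$ matrix with diagonal entries $2g-3$ and off-diagonal entries $-2$.

A principal submatrix of $G$ of order $q$ has eigenvalue $2g-1-2q$ on the all-ones vector, and its other eigenvalues equal $2g-1$. So every proper principal submatrix is positive definite, while $G$ has a negative eigenvalue. Let $G_0$ be the submatrix on indices $2,\dots,g$, and let $\theta$ be its scalar Schur complement in $G$. Then $\theta<0$.

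Divide $gs$ variables into $g$ groups of size $s$, and let $\gamma(x)$ be the group of $x$. Set $\sigma_{xy}=G_{\gamma(x)\gamma(y)}$ for $x\neq y$, and give all variables a variance $\tau$, chosen below. Example 2 is the case $g=s=3$.

*The full set needs more than $m$ factors.* Let $M$ be positive semidefinite with these off-diagonal entries, and write $M_{xx}=2g-3+\delta_x$. Suppose each group contained a variable with $\delta_x\le0$. The submatrix of $M$ on these variables would be $G$ plus a nonpositive diagonal matrix, which is not positive semidefinite. Hence some group, say the first, has $\delta_x>0$ throughout.

Consider the following submatrix of $M$. Its rows are the first group and one variable from each other group. Its columns are the first group and a different variable from each other group. The block formed by the other groups is $G_0$, and its Schur complement is the $s\times s$ matrix
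$$
\operatorname{diag}(\delta_x)+\theta J .
$$
This has rank at least $s-1$. Therefore
$$
\operatorname{rank}M\ge (g-1)+(s-1)=m+1 .
$$

*Every proper subset fits $m$ factors.* By symmetry, we may delete a variable from the first group. Set $\delta_x=-\theta(s-1)$ on the remaining $s-1$ variables of that group, and $\delta_x=0$ elsewhere. Within each other group the rows are now identical, so it suffices to retain one of them.

The Schur complement of $G_0$ is then $-\theta(s-1)$ times the identity plus $\theta J$, of order $s-1$. It is positive semidefinite with rank $s-2$. The resulting $M$ is therefore positive semidefinite with rank $(g-1)+(s-2)=m$. Finally, choose $\tau$ larger than these communalities and large enough that $\Sigma$ is positive definite. ∎

For the last claim of Example 3, take $\tau$ so large that $\sum_{x<y}|\sigma_{xy}|<\tau$. The mass function
$$
2^{-p}\Bigl(1+\tau^{-1}\sum_{x<y}\sigma_{xy}z_xz_y\Bigr),\qquad z\in\{-1,1\}^p,
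$$
has covariance matrix $\Sigma/\tau$. Every function of a binary variable is affine, so solutions in Example 3 correspond to scalar solutions with zero error variances allowed. The rank bound above did not use any upper limit on the communalities, and so it applies unchanged.

### S1.4 Proof of Proposition 2

The real parameters of $F_{p,m}$ are Zariski dense among complex pairs $(\Psi,\Lambda)$ with $\Psi$ diagonal. The image of the complex parametrization is constructible by Chevalley's theorem, so its Zariski and Euclidean closures coincide. Also, every complex symmetric matrix of rank at most $m$ has the form $\Lambda\Lambda^{\mathrm T}$. Thus $\Sigma\in Z_{p,m}$ if and only if there are symmetric matrices $M^{(n)}$, of rank at most $m$, whose off-diagonal entries converge to those of $\Sigma$.

Given such matrices, pass to a subsequence along which each diagonal entry either converges or tends to infinity in modulus. Let $I$ index the divergent entries. The block $M^{(n)}_I$ is eventually invertible, and its inverse tends to zero. Its Schur complement has rank at most $m-|I|$. It converges to a matrix that agrees with $\Sigma_{N\setminus I}$ off the diagonal, and the rank bound passes to the limit.

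Conversely, take such a matrix on $N\setminus I$ and extend it by zeros. Order $N$ so that $I$ comes first, and let $e_x$ denote the coordinate vectors. For each $x\in I$, add $u_xu_x^{\mathrm T}$, where
$$
u_x=t^{-1}e_x+t\sum_{y>x}\sigma_{xy}e_y .
$$
The sum has rank at most $m$, and its off-diagonal entries converge to those of $\Sigma$ as $t\to0$. ∎

### S1.5 Proof of Theorem 2

Necessity holds because principal submatrices of members of $F_{p,m}$ fit $m$ factors. Sharpness follows from Example 1. For sufficiency, suppose there is a counterexample and pass to a minimal subset. We may then assume that $p\ge2m+3$, that $\Sigma\notin Z_{p,m}$, and that $\Sigma_{N\setminus\{j\}}\in Z_{p-1,m}$ for every $j$.

*Step 1: spaces of residuals.* For $w\in\mathbb C^N$ and $x\in N$, put
$$
\pi_x(w)=\Bigl(w_x,\ \sum_{y\ne x}\sigma_{xy}w_y\Bigr)\in\mathbb C^2 .
$$
Symmetry of $\Sigma$ gives
$$
\sum_{x\in N}\det\{\pi_x(w),\pi_x(w')\}=0\quad\text{for all }w,w'. \tag{S.5}
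$$
For $a\in\mathbb C$, let $\ell(a)$ be the line spanned by $(1,-a)$, and let $\ell(\infty)$ be the line spanned by $(0,1)$. For $d\in(\mathbb C\cup\{\infty\})^N$, define
$$
K(d)=\{w:\ \pi_x(w)\in\ell(d_x)\text{ for all }x\in N\}.
$$

Let $I=\{x:d_x=\infty\}$. Then $K(d)$ is the kernel of $\Sigma_{N\setminus I}$ with its diagonal replaced by $d$, extended by zeros on $I$. By Proposition 2, our assumptions have two consequences:

- the maximum of $\dim K(d)$ over all $d$ is $\nu=p-1-m$;
- for every $j$, this maximum is attained by some $d$ with $d_j=\infty$.

Note that $2\nu>p$.

*Step 2: a set with many residuals.* Fix a maximizer $d$. For $C\subseteq N$, let
$$
R(C)=\{w\in K(d):\pi_x(w)=0\text{ for all }x\notin C\}.
$$
Since $2\dim R(N)>|N|$, there is an inclusion-minimal set $C$ with $2\dim R(C)>|C|$.

Let $D\subseteq C$ be nonempty, and write $\pi_D=(\pi_x)_{x\in D}$. The kernel of $\pi_D$ on $R(C)$ is $R(C\setminus D)$. Minimality gives $2\dim R(C\setminus D)\le|C|-|D|$, and hence
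$$
\dim\pi_D\{R(C)\}>|D|/2 . \tag{S.6}
$$
Since $R(C)\ne0$, there are $w\in R(C)$ and $j\in C$ with $w_j\ne0$. In particular, $d_j\ne\infty$.

*Step 3: exchange.* Take a maximizer $d'$ with $d'_j=\infty$, and set $D=\{x\in C:d'_x\ne d_x\}$. This set contains $j$. Put $q=\dim\pi_D\{R(C)\}$.

Apply (S.5) to $w\in R(C)$ and $w'\in K(d')$. The terms outside $C$ vanish because $\pi_x(w)=0$. The terms in $C\setminus D$ vanish because both vectors lie on the same line. So $\pi_D\{R(C)\}$ and $\pi_D\{K(d')\}$ are orthogonal under the sum of the determinants over $D$.

This pairing between $\bigoplus_{x\in D}\ell(d_x)$ and $\bigoplus_{x\in D}\ell(d'_x)$ is nondegenerate, since the two lines differ at every $x\in D$. Thus $\dim\pi_D\{K(d')\}\le|D|-q$. The subspace $K_0=\{w'\in K(d'):\pi_D(w')=0\}$ therefore satisfies
$$
\dim K_0\ge\nu-|D|+q .
$$

Let $\widetilde d$ equal $d$ on $C$ and $d'$ outside $C$. Both $K_0$ and $R(C)$ lie in $K(\widetilde d)$. The map $\pi_D$ vanishes on $K_0$ and has rank $q$ on $R(C)$. By (S.6),
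$$
\dim K(\widetilde d)\ge\dim K_0+q\ge\nu-|D|+2q>\nu .
$$
This contradicts the maximality of $\nu$. ∎

### S1.6 Proof of Theorem 3

Suppose the claim fails. Then there are matrices $\Sigma^n$, on index sets $N_n$ and with entries bounded by one, such that $\Delta_{\rm loc}(\Sigma^n)\to0$ and $\Delta(\Sigma^n)>\epsilon$.

Fix a nonprincipal ultrafilter on the positive integers, and take all limits along it. Let $N^*$ be the set of sequences $x=(x_n)$ with $x_n\in N_n$, where two sequences are identified if they agree on a member of the ultrafilter. Put $\sigma^*_{xy}=\lim\sigma^n_{x_ny_n}$.

Consider any set of at most $p^*_m$ elements of $N^*$. The corresponding submatrices of $\Sigma^n$ are approximated with vanishing error by factor models, whose loadings are bounded. Taking limits gives vectors $\lambda_x\in\mathbb R^m$ with
$$
\lambda_x^{\mathrm T}\lambda_y=\sigma^*_{xy}\quad(x\ne y),\qquad\|\lambda_x\|^2\le\sigma^*_{xx}. \tag{S.7}
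$$
By Theorem 1(a) with $\mathcal D_x=(-\infty,\sigma^*_{xx}]$, the system (S.7) is solvable on every finite subset of $N^*$. Its constraints are closed and confine each $\lambda_x$ to the unit ball. By Tychonoff's theorem, it is solvable on all of $N^*$.

Choose $b^1,\dots,b^r\in N^*$ whose loadings form a basis of the span of all the $\lambda_x$. Let $f_1,\dots,f_r$ be the dual basis in that span. For $x\notin\{b^1,\dots,b^r\}$, we then have $\lambda_x=\sum_a\sigma^*_{xb^a}f_a$.

The indices $b^1_n,\dots,b^r_n$ are distinct for all $n$ in a member of the ultrafilter. For those $n$, define loadings on $N_n$ by
$$
\lambda^n_{b^a_n}=\lambda_{b^a},\qquad
\lambda^n_z=\sum_{a=1}^r\sigma^n_{zb^a_n}f_a\quad\text{for all other }z\in N_n .
$$
Then $\lim\lambda^n_{x_n}=\lambda_x$ for every sequence $x=(x_n)$.

Let $\widetilde\Sigma^n$ have off-diagonal entries $(\lambda^n_z)^{\mathrm T}\lambda^n_{z'}$ and diagonal entries $\max(\sigma^n_{zz},\|\lambda^n_z\|^2+1/n)$. This matrix fits $m$ factors. Choose $(x_n,y_n)$ to index an entry of $\widetilde\Sigma^n-\Sigma^n$ with largest absolute value. By (S.7), that entry has limit zero. This contradicts $\Delta(\Sigma^n)>\epsilon$. ∎

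### S1.7 Proof of Proposition 3

The function $\Delta_{\rm loc}$ is 1-Lipschitz in $\|\cdot\|_{\max}$ and vanishes on $F_{p,m}$. Under $\mathbb H_0$ we therefore have $\Delta_{\rm loc}(\widehat\Sigma)\le\|\widehat\Sigma-\Sigma\|_{\max}$, which proves (a).

Under the conditions of (b), Theorem 3 gives $\Delta_{\rm loc}(\Sigma)>\eta$, where $\eta>0$ does not depend on $n$ or $p$. Hence
$$
\Delta_{\rm loc}(\widehat\Sigma)>\eta-\|\widehat\Sigma-\Sigma\|_{\max},
$$
and the right side exceeds $t_n$ with probability tending to one. ∎
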